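\documentclass{amsart}
\usepackage{amsmath,amssymb}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\ddbar}{i\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title{Finiteness of K\"ahler surfaces with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a compact K\"ahler surface with Ricci curvature at least $-1$ and diameter at most $D$.
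We show that $X$ belongs to a finite list of deformation classes which depends only on $D$. No lower
bound on the volume is assumed. For small $D$ we determine the list: it consists of the
deformation classes that contain a K\"ahler surface of non-negative Ricci curvature.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and main result}

Let $(X,\omega)$ be a compact K\"ahler manifold, and let $D>0$ be a real number such that
\begin{equation}\label{hyp}
\Ric(\omega)\geq-\omega,\qquad \diam(X,\omega)\leq D.
\end{equation}
Since Cheeger's work \cite{Che70} it has been a basic problem to decide which bounds on the curvature and the
size of a manifold leave only finitely many possibilities for its topology. In real dimension four
Cheeger and Naber \cite{CN15} proved finiteness under a two-sided Ricci bound, an upper bound on the diameter and
a lower bound on the volume. For Riemannian metrics the conditions \eqref{hyp} are far from sufficient:
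there are four-manifolds of positive Ricci curvature with arbitrarily large second Betti number \cite{SY93},
even with diameter one and volume bounded below \cite{Per97}.

K\"ahler metrics behave better. For non-collapsed K\"ahler surfaces satisfying \eqref{hyp}, Jiang and Wei \cite{JW}
obtained finiteness from an $L^2$ bound on the scalar curvature. The strongest result so far is a recent theorem of Dai and Liu:

\begin{theorem}\label{dailiu}\cite[Thm.1.8]{DL26}
Fix $n\geq1$ and $D,v>0$. The compact K\"ahler manifolds of dimension $n$ which satisfy \eqref{hyp} and
$\vol(X,\omega)\geq v$ form finitely many deformation classes.
\end{theorem}

The proof is based on the complex structure of non-collapsed Gromov--Hausdorff limits, so it uses the bound on the
volume in an essential way. On the other hand the conditions \eqref{hyp} do allow the volume to go to zero. This happens for
flat tori, for products with a small sphere, and for Ricci-flat metrics on elliptic K3 surfaces \cite{GW00}.
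We are thus led to the following

\begin{question}\label{question}
Does Theorem \ref{dailiu} hold without the assumption on the volume?
\end{question}

A Ricci-flat metric can be rescaled to satisfy \eqref{hyp}, so for $n\geq3$ a positive answer would
imply that there are finitely many families of Calabi--Yau manifolds of dimension $n$. This is open (see \cite{Xu26}
for a bound on the Hodge numbers of threefolds), and we prove nothing for $n\geq 3$.
In this paper we settle Question \ref{question} for surfaces:

\begin{theorem}\label{theoremmain}
For every $D>0$, the compact K\"ahler surfaces satisfying \eqref{hyp} form finitely many deformation classes.
Moreover there is an absolute constant $c$ such that every such surface $X$ has the following properties:
\begin{itemize}
\item The Betti numbers of $X$ are at most $e^{c(1+D)}$.
\item If $X$ has Kodaira dimension one, the number of multiple fibres of its elliptic fibration and their multiplicities
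are at most $e^{c(1+D)}$.
\end{itemize}
\end{theorem}

The proof does not use Theorem \ref{dailiu} or any limit space. The class $2\pi c_1(X)+[\omega]$ is nef, so its
self-intersection bounds $K_X^2$ from below in terms of $c_1(X)\cdot\omega$. We show in Proposition \ref{propositionscalar} that
this last number is controlled by the irregularity and the first eigenvalue of the Laplacian, which gives the bound on the Betti numbers.
The main difficulty is that the Betti numbers do not see multiple fibres: for instance the Dolgachev surfaces form infinitely many deformation classes, although they are all homeomorphic. A multiple fibre of multiplicity $m$
allows us to construct two volume forms with plurisubharmonic logarithms whose ratio oscillates by an amount that grows with $m$
(Lemma \ref{lemmaspread}). This is incompatible with \eqref{hyp} if $m$ is large.

By Ehresmann's theorem we obtain

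\begin{corollary}
For every $D>0$, the compact K\"ahler surfaces satisfying \eqref{hyp} have finitely many oriented
diffeomorphism types. In particular they have finitely many fundamental groups.
\end{corollary}

Both statements fail for Hermitian metrics, as one sees from the Hopf surfaces $S^1\times (S^3/\Z_k)$
with their product metrics.

\subsection{Almost non-negative Ricci curvature}

Almost non-negative Ricci curvature is closely related to the nefness of the anticanonical class, cf.\ \cite{DPS93}.
Our estimates improve when $D$ tends to zero, and for small $D$ they identify the finite list in Theorem \ref{theoremmain}:

\begin{theorem}\label{theoremgap}
There is an absolute constant $\varepsilon>0$ with the following property. A compact K\"ahler surface satisfying \eqref{hyp}
with $D=\varepsilon$ is
\begin{itemize}
\item a rational surface with $K_X^2\geq0$, or
\item a $\PP^1$-bundle over an elliptic curve, or
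\item a torus, a bielliptic surface, a K3 surface or an Enriques surface.
\end{itemize}
In particular it is deformation equivalent to a K\"ahler surface of non-negative Ricci curvature.
\end{theorem}

Conversely a metric of non-negative Ricci curvature satisfies \eqref{hyp} after rescaling. So each of these deformation classes occurs for every $D>0$.

\section{Notation and basic facts}

All manifolds are connected. Our reference for compact complex surfaces is \cite{BHPV04}.
Deformation equivalence is the equivalence relation generated by pairs of fibres of proper holomorphic submersions over
complex manifolds. We use the same letter for a closed form and its cohomology class.

Let $(X,\omega)$ be a compact K\"ahler surface. We set $q=h^{1,0}(X)$ and $p_g=h^{2,0}(X)$. The Ricci form
represents $2\pi c_1(X)=-2\pi K_X$. We denote by $V=\frac12\int_X\omega^2$ the volume and by $\mu=\omega^2/2V$ the normalised volume form.
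All $L^p$ norms are taken with respect to $\mu$.
The Riemannian Laplacian is $\Delta\varphi=2\tr_\omega(\ddbar\varphi)$. We write $\lambda_1$ for the first non-zero eigenvalue of $-\Delta$ and
$P_t=e^{t\Delta}$ for the heat semigroup. Finally $H\geq1$ is the maximum of the kernel of $P_1$ with respect to $\mu$.

If $X$ satisfies \eqref{hyp}, the notation
$$
A\lesssim B
$$
means that $A\leq e^{c(1+D)}B$ for some absolute constant $c$. We have
\begin{equation}\label{liyau}
V\lesssim D^4,\qquad \lambda_1^{-1}\lesssim D^2,\qquad H\lesssim1 .
\end{equation}
These estimates hold on every closed Riemannian four-manifold with $\Ric\geq-1$ and diameter at most $D$. The first is Bishop's inequality and the second is
due to Li and Yau \cite{LY80}. For the third, the heat kernel at time one with respect to the Riemannian measure is at most
$C\vol(B_1(x))^{-1/2}\vol(B_1(y))^{-1/2}$ with $C$ an absolute constant \cite[Sect.3]{LY86}, and $V\lesssim\vol(B_1(x))$ by the Bishop--Gromov inequality.

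The next two lemmas are standard consequences of \eqref{liyau}; the argument for the second one goes back to Li \cite{Li80}.

\begin{lemma}\label{lemmapsh}
Suppose that $X$ satisfies \eqref{hyp}. Let $\varphi\not\equiv-\infty$ be a quasi-plurisubharmonic function on $X$ such that $\ddbar\varphi\geq-\omega$, and set
$\bar\varphi=\int_X\varphi\,d\mu$. Then we have
$$
\|e^\varphi\|_\infty\lesssim\|e^\varphi\|_1,\qquad \|\varphi-\bar\varphi\|_1\lesssim1.
$$
\end{lemma}

\begin{proof}
Since $\Delta\varphi\geq-4$ in the sense of distributions, the function $P_t\varphi+4t$ is non-decreasing in $t$. It converges to $\varphi$ in $L^1$ as $t\to0$, so
\begin{equation}\label{submean}
\varphi\leq P_t\varphi+4t
\end{equation}
almost everywhere. By Jensen's inequality we get $e^\varphi\leq e^4P_1(e^\varphi)\leq e^4H\|e^\varphi\|_1$. This is the first estimate.

For the second one we may assume that $\bar\varphi=0$. Let $s<\infty$ be the essential supremum of $\varphi$, so that $\|\varphi\|_1\leq2s$.
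The operator $P_1$ has norm at most $H^{1/2}$ from $L^1$ to $L^2$ and from $L^2$ to $L^\infty$. Hence
$$
\|P_{t+2}\varphi\|_\infty\leq He^{-\lambda_1t}\|\varphi\|_1\leq2He^{-\lambda_1t}s.
$$
For $t=\lambda_1^{-1}\log(4H)$ the inequality \eqref{submean} yields $s\leq s/2+4(t+2)$. Thus $s\lesssim1$ by \eqref{liyau}.
\end{proof}

\begin{lemma}\label{lemmaforms}
If $X$ satisfies \eqref{hyp}, then $q\lesssim1$ and $p_g\lesssim1$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a holomorphic $p$-form, with $p\in\{1,2\}$. The Bochner formula gives $\Delta|\alpha|^2\geq-4|\alpha|^2$. So
$e^{4t}P_t|\alpha|^2$ is non-decreasing in $t$, and $|\alpha|^2\leq e^4H\|\alpha\|_2^2$. Let $\alpha_1,\dots,\alpha_N$ be an orthonormal basis of
$H^0(X,\Omega^p_X)$. The function $\sum|\alpha_j|^2$ does not depend on the basis, and for a given point we can choose the basis such that at
most two of the $\alpha_j$ are non-zero at this point. Hence $\sum|\alpha_j|^2\leq2e^4H$, and integrating we find $N\leq2e^4H$.
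\end{proof}

We will also use Hersch's upper bound for $\lambda_1$ \cite{Her70}. It was extended to curves of higher genus in \cite{YY80} and to holomorphic maps from
K\"ahler manifolds in \cite{BLY94}; the same proof works for meromorphic functions.

\begin{lemma}\label{lemmahersch}
Let $(X,\omega)$ be a compact K\"ahler surface.
\begin{itemize}
\item If $h$ is a non-constant meromorphic function on $X$ with polar divisor $P$, then $\lambda_1V\leq8\pi\,\omega\cdot P$.
\item If $X\to B$ is a fibration onto a curve with general fibre $F$, then $\lambda_1V\leq8\pi(q+1)\,\omega\cdot F$.
\end{itemize}
\end{lemma}

\begin{proof}
Identify $\PP^1$ with the unit sphere in $\R^3$, with area form $\sigma$. The measure $h_*\mu$ has no atoms. By Hersch's lemma we can compose $h$ with a M\"obius transformation so that
its three components $h_1,h_2,h_3$ have mean zero; this does not change the class of $P$. The $h_j$ are bounded and smooth outside a finite set. Computing on a resolution of the indeterminacies of $h$ we obtain
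$$
\sum_j\int_X|\nabla h_j|^2\,\frac{\omega^2}{2}=2\int_Xh^*\sigma\wedge\omega=8\pi\,\omega\cdot P.
$$
In particular $h_j\in W^{1,2}(X)$. Since $\sum h_j^2=1$, the first statement follows from the variational description of $\lambda_1$.

For the second statement note that $B$ has genus at most $q$. So it carries a non-constant meromorphic function of degree at most $q+1$, which we pull back to $X$.
\end{proof}

Finally we collect the results from the classification of surfaces that we need.

\begin{theorem}\label{theoremclassification}
Each of the following families consists of finitely many deformation classes:
\begin{enumerate}
\item the $\PP^1$-bundles over curves of a given genus; there are two classes, distinguished by the parity of the degree \cite{BHPV04,FM94};
\item the minimal K\"ahler surfaces of Kodaira dimension zero \cite{BHPV04};
\item the minimal surfaces of general type with given $K^2$ and $\chi(\sO)$ \cite{Gie77};
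\item the relatively minimal elliptic surfaces with given $\chi(\sO)>0$, given genus of the base and given multiplicities of the multiple fibres
\cite[Ch.I, Thm.7.6]{FM94}.
\end{enumerate}
\end{theorem}

\begin{remark}\label{remarkblowup}
Let $\mathcal S\to T$ be a smooth proper family of surfaces over a manifold $T$. The blow-up of $\mathcal S\times_T\mathcal S$ along the diagonal is a smooth proper family over $\mathcal S$
which contains every one-point blow-up of every fibre. Thus the deformation class of a $k$-fold blow-up of a surface $S$ depends only on $k$ and
on the deformation class of $S$.
\end{remark}

\section{The twisted anticanonical class}

In this section we bound the Betti numbers. We start with an inequality that does not require any assumption on the curvature.
In the non-collapsed case, a local bound for the total scalar curvature holds in every dimension by \cite{JL26}.

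\begin{proposition}\label{propositionscalar}
For every compact K\"ahler surface $(X,\omega)$ one has
$$
c_1(X)\cdot\omega\leq\frac{96\pi(q+1)}{\lambda_1}.
$$
\end{proposition}

\begin{proof}
We may assume that $c_1(X)\cdot\omega>0$. Then $p_g=0$, so $X$ is projective and $\omega$ is the class of an ample $\R$-divisor. Set
$$
t:=\frac{4V}{c_1(X)\cdot\omega}.
$$
Then $(\omega+tK_X)\cdot\omega=-2V<0$, so $\omega+tK_X$ is not pseudoeffective.

Consider a smooth projective surface $Y$ with a nef class $A$ such that $A+tK_Y$ is not pseudoeffective. This class is not nef, so it is negative on some extremal ray
of the Mori cone. The ray is $K_Y$-negative, hence it can be contracted \cite[Thm.1.28]{KM98}. Suppose that the contraction $\pi:Y\to Y'$ blows down a $(-1)$-curve $E$.
Then $A':=\pi_*A$ is nef and
$$
A+tK_Y=\pi^*(A'+tK_{Y'})+aE
$$
with $a>0$. So $A'+tK_{Y'}$ is not pseudoeffective either.

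Starting from $(X,\omega)$ we therefore arrive at a birational morphism $\pi:X\to Y$, where $Y$ is either $\PP^2$ or a $\PP^1$-bundle over a curve,
and a line, respectively a fibre, $F\subset Y$ satisfies $(\pi_*\omega+tK_Y)\cdot F<0$. Thus
$$
\omega\cdot\pi^*F<-tK_Y\cdot F\leq3t.
$$
We apply Lemma \ref{lemmahersch} to the quotient of two general linear forms in the first case and to the ruling in the second case. This gives
$\lambda_1V\leq24\pi(q+1)t$, which is the statement.
\end{proof}

\begin{corollary}\label{corollarybetti}
If $X$ satisfies \eqref{hyp}, then $-K_X^2\lesssim D^2$ and $b_k(X)\lesssim1$ for all $k$.
\end{corollary}

\begin{proof}
The class $2\pi c_1(X)+\omega$ is represented by the semipositive form $\Ric(\omega)+\omega$, so
$$
0\leq(2\pi c_1(X)+\omega)^2=4\pi^2K_X^2+4\pi\,c_1(X)\cdot\omega+2V.
$$
By Proposition \ref{propositionscalar}, Lemma \ref{lemmaforms} and \eqref{liyau} we have $c_1(X)\cdot\omega\lesssim D^2$ and $V\lesssim D^2$.
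This shows the first statement. We have $b_1(X)=b_3(X)=2q$, and Noether's formula gives
$$
b_2(X)=10-8q+12p_g-K_X^2.
$$
So the second statement follows from the first one and Lemma \ref{lemmaforms}.
\end{proof}

\section{Elliptic surfaces}

\subsection{Setup}\label{subsectionsetup}

Let $X$ be a compact K\"ahler surface of Kodaira dimension one which satisfies \eqref{hyp}. Let $\pi:X\to S$ be the map to its minimal model, which is again K\"ahler, and let $f:S\to B$ be the elliptic fibration.
Denote by $g\leq q$ the genus of $B$. Let $p_1,\dots,p_r\in B$ be the points with a multiple fibre, and let $m_1,\dots,m_r\geq2$ be the multiplicities.
By Kodaira's canonical bundle formula \cite[Ch.V, Sect.12]{BHPV04}, the class $K_S$ is $\Q$-linearly equivalent to the pull-back of a $\Q$-divisor on $B$ of degree
$$
\delta:=2g-2+\chi(\sO_S)+\sum_{j=1}^r\Big(1-\frac1{m_j}\Big)>0,
$$
and we have $\chi(\sO_S)\geq0$. As in Hurwitz's theorem, a positive number of this form satisfies
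\begin{equation}\label{hurwitz}
\delta\geq\frac1{42}.
\end{equation}
If $\zeta$ is a local coordinate centred at $p_j$, the divisor of $\zeta\circ f$ is divisible by $m_j$. So locally on $S$ the function $\zeta\circ f$ is the $m_j$-th power of a holomorphic function.

\begin{lemma}\label{lemmadelta}
In the situation above we have $\delta\lesssim D^2$ and $r\lesssim1$.
\end{lemma}

\begin{proof}
Let $F$ be a general fibre of $f\circ\pi$. The divisor $K_X-\pi^*K_S$ is effective and $\omega-2\pi K_X$ is nef, so
$$
\delta\,\omega\cdot F\leq K_X\cdot\omega\leq V/\pi.
$$
Lemma \ref{lemmahersch} now gives $\delta\leq8(q+1)/\lambda_1\lesssim D^2$. Finally we have $r\leq2\delta+4$.
\end{proof}

\subsection{A lemma on subharmonic functions}

We denote by $dx\,dy$ the Lebesgue measure on $\C$.

\begin{lemma}\label{lemmaspread}
Let $U$ be a subharmonic function on $\C$ such that $U\leq\log^+|z|+O(1)$. Let $\beta>0$, and suppose that $e^{-2(1+\beta)U}dx\,dy$ has finite mass.
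Denote by $\nu$ the probability measure proportional to it. Then for every $a\in\R$ we have
$$
\int_\C|U-a|\,d\nu\geq\frac1{8\beta}-\frac12.
$$
\end{lemma}

\begin{proof}
Adding a constant to $U$ we may assume that $\nu=e^{-2bU}dx\,dy$, where $b:=1+\beta$. Let $A(\tau)<\infty$ be the area of $\{U<\tau\}$.
We claim that $e^{-2\tau}A(\tau)$ is non-decreasing. This is a form of Carleman's inequality \cite{Car18}.

{\em Proof of the claim.}
Let $U_k$ be the convolution of $\max(U,\log^+|z|-k)$ with a standard radial mollifier of radius $1/k$. These functions decrease to $U$, so the areas of their sublevel sets
increase to $A(\tau)$. Hence for the proof of the claim we may assume that $U$ is smooth and $U=\log^+|z|+O(1)$. Then $U$ is proper and $\int_\C\Delta U\,dx\,dy=2\pi$.
Let $\tau$ be a regular value with $A(\tau)>0$, and let $L$ be the length of the curve $\{U=\tau\}$. The isoperimetric inequality, the Cauchy--Schwarz inequality and Stokes' theorem give
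$$
4\pi A(\tau)\leq L^2\leq\int_{U=\tau}|\nabla U|\cdot\int_{U=\tau}\frac1{|\nabla U|}\leq2\pi A'(\tau).
$$
So by Sard's theorem the non-decreasing function $\log A$ has derivative at least $2$ almost everywhere on $\{A>0\}$. This shows the claim.

Now set $\rho(\tau):=2bA(\tau)e^{-2b\tau}$. By Fubini's theorem, for every measurable function $\psi\geq0$ on $\R$ we have
\begin{equation}\label{fubini}
\int_\R\psi(\tau)\rho(\tau)\,d\tau=\int_\C\int_0^\infty\psi(U+s)\,2be^{-2bs}\,ds\,d\nu.
\end{equation}
In particular $\rho$ is a probability density. By the claim $e^{2\beta\tau}\rho(\tau)$ is non-decreasing, so
$$
1\geq\int_\tau^\infty\rho\geq\frac{\rho(\tau)}{2\beta}
$$
for every $\tau$. A probability density which is bounded by $2\beta$ satisfies $\int|\tau-a|\rho(\tau)\,d\tau\geq1/(8\beta)$. On the other hand \eqref{fubini} shows that this integral
is at most $\int|U-a|\,d\nu+1/(2b)$.
\end{proof}

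\subsection{The multiplicities}

\begin{proposition}\label{propositionmult}
In the situation of Subsection \ref{subsectionsetup} we have $m_j\lesssim1$ for all $j$.
\end{proposition}

\begin{proof}
We write $p=p_j$ and $m=m_j$.

{\em First case: $g\geq1$.}
The curve $B$ with a single cone point of order $m$ at $p$ is a hyperbolic orbifold. Let $\omega_B$ be its metric of curvature $-1$.
As we noted in Subsection \ref{subsectionsetup}, the map $f\circ\pi$ lifts locally to the orbifold charts. So $u:=\tr_\omega\big((f\circ\pi)^*\omega_B\big)$ is a smooth function
on $X$, and on the set $\{u>0\}$ the Chern--Lu inequality reads
$$
\tr_\omega(\ddbar\log u)\geq u-1,
$$
cf.\ \cite{Yau78a}. By the maximum principle we have $u\leq1$, so $f\circ\pi$ does not increase distances. Thus $B$ is the image of a hyperbolic disc of radius $D$, centred at a preimage of $p$, modulo a group of rotations of order $m$.
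Comparing areas we find
$$
2\pi\Big(2g-1-\frac1m\Big)\leq\frac{2\pi(\cosh D-1)}m,
$$
and therefore $m\leq\cosh D$.

{\em Second case: $g=0$.}
Choose a coordinate $z$ on $B=\PP^1$ such that $p=\infty$. For $k$ sufficiently divisible there is a section $s\in H^0(S,kK_S)$ with divisor $k\delta f^*(\infty)$. It defines a volume form
$\Upsilon:=|s|^{2/k}$ on $S$. In local coordinates the logarithm of the density of $\Upsilon$ is pluriharmonic over $\C$. The same holds for $|z\circ f|^{2\delta}\Upsilon$ near the fibre over $\infty$.
On the set of regular values of $f$ we define a function $W$ by
$$
f_*\Upsilon=e^{-2W}dx\,dy.
$$
Set $M:=1+\delta+\frac1m$. We claim that $W$ extends to a subharmonic function on $\C$, and that $W\leq M\log^+|z|+O(1)$.

{\em Proof of the claim.}
Over a small disc of regular values we can write $s=(dz\wedge\eta)^k$, where $\eta$ is a holomorphic family of non-zero holomorphic one-forms on the fibres.
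The periods of $\eta$ are $w(z)$ and $w(z)\tau(z)$, with $w$ and $\tau$ holomorphic, $w\neq0$ and $\operatorname{Im}\tau>0$. Then $e^{-2W}$ is a constant multiple of
$|w|^2\operatorname{Im}\tau$, so $W$ is subharmonic on the disc.

Fix a K\"ahler form $\omega_S$ on $S$, and let $\zeta$ be a local coordinate on $B$. By the coarea formula the density of $f_*(\omega_S^2)$ with respect to $i\,d\zeta\wedge d\bar\zeta$
is a constant multiple of the fibre integral
$$
\int_{f^{-1}(\zeta)}|d(\zeta\circ f)|^{-2}\,\omega_S.
$$
All the smooth fibres have the same area. Near a critical value in $\C$ the norm $|d(\zeta\circ f)|$ is bounded, so this density is bounded below by a positive constant. Hence $W$ is bounded above and extends as a subharmonic function.

Near $\infty$ we take $\zeta=1/z$. Since $\zeta\circ f$ is locally an $m$-th power, we have $|d(\zeta\circ f)|\leq C|\zeta\circ f|^{1-1/m}$ with a constant $C$ depending on $S$.
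Thus the density is at least a constant times $|\zeta|^{-2+2/m}$. We pass to the coordinate $z$ and use that $\Upsilon$ is comparable to $|z\circ f|^{-2\delta}\omega_S^2$. This shows that $e^{-2W}$ is at least a constant times
$$
|z|^{-2\delta}\,|z|^{2-2/m}\,|z|^{-4}=|z|^{-2M}
$$
for large $|z|$, and proves the claim.

The function $U:=W/M$ is thus subharmonic and satisfies $U\leq\log^+|z|+O(1)$. Consider the second volume form
$$
\Upsilon':=e^{2\delta\,U\circ f}\,\Upsilon.
$$
The logarithm of its local density is plurisubharmonic over $\C$. Near the fibre over $\infty$ it is the sum of a pluriharmonic function and of $2\delta(U-\log|z|)\circ f$, which is bounded above. So it extends
as a plurisubharmonic function. In particular $\Upsilon'$ has finite mass, and by construction
$$
f_*\Upsilon'=e^{-2(M-\delta)U}dx\,dy=e^{-2(1+1/m)U}dx\,dy.
$$
Denote by $\nu$ the probability measure proportional to $f_*\Upsilon'$.

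We now bring in the metric $\omega$. Write $\pi^*\Upsilon=e^\varphi\mu$ and $\pi^*\Upsilon'=e^{\varphi'}\mu$. The logarithms of the local densities of these two volume forms on $X$ are plurisubharmonic, so
$$
\ddbar\varphi\geq\Ric(\omega)\geq-\omega,\qquad\ddbar\varphi'\geq\Ric(\omega)\geq-\omega.
$$
Moreover $\varphi'-\varphi=2\delta\,U\circ f\circ\pi$. Let $a$ be the mean value of $U\circ f\circ\pi$ with respect to $\mu$. The second estimate of Lemma \ref{lemmapsh}, applied to $\varphi$ and $\varphi'$, together with \eqref{hurwitz} gives
$$
\int_X|U\circ f\circ\pi-a|\,d\mu\lesssim1.
$$
By the first estimate, applied to $\varphi'$, we have $\nu\lesssim(f\circ\pi)_*\mu$. Hence $\int_\C|U-a|\,d\nu\lesssim1$.
By Lemma \ref{lemmaspread} with $\beta=1/m$ this integral is at least $\frac m8-\frac12$. Thus $m\lesssim1$.
\end{proof}

\subsection{Elliptic surfaces with $\chi(\sO_S)=0$}

Statement (4) of Theorem \ref{theoremclassification} fails for $\chi(\sO_S)=0$, because principal elliptic bundles can have arbitrary Chern classes.
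For K\"ahler surfaces it remains true. This is classical, and we include the argument.

\begin{lemma}\label{lemmachizero}
The minimal K\"ahler surfaces $S$ of Kodaira dimension one with $\chi(\sO_S)=0$ and given invariants $g,m_1,\dots,m_r$ form finitely many deformation classes.
\end{lemma}

\begin{proof}
The topological Euler characteristic of $S$ is zero, so every singular fibre is a multiple of a smooth elliptic curve. Since $\delta>0$ we have $B=\HH/\Gamma$ for a Fuchsian group $\Gamma$ of signature $(g;m_1,\dots,m_r)$.
The normalisation $\widetilde S$ of $S\times_B\HH$ is an unramified $\Gamma$-cover of $S$, and $\widetilde S\to\HH$ is a smooth elliptic fibration. Its $j$-invariant is holomorphic and $\Gamma$-invariant, hence constant.
Since $\HH$ is contractible and Stein, we obtain $\widetilde S\simeq\HH\times E$ for an elliptic curve $E$. An element $\gamma\in\Gamma$ acts by
$$
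(\tau,w)\mapsto\big(\gamma\tau,\ \epsilon(\gamma)w+t_\gamma(\tau)\big),
$$
where $\epsilon$ is a homomorphism to the group of linear automorphisms of $E$.

Pull back a K\"ahler form from $S$ and average it over the translations of $E$. Since $\Gamma$ normalises the group of translations, the result is $\Gamma$-invariant. It can be written as
$$
ia\,(dw+\alpha)\wedge\overline{(dw+\alpha)}+\omega_0,
$$
where $\alpha$ is a $(1,0)$-form on $\HH$ and $\omega_0$ is a $(1,1)$-form on $\HH$. The coefficient $a>0$ is constant because the fibres have the same area. The form is closed, so $d\alpha=0$ and $\alpha=dh$ with $h$ holomorphic.
After replacing $w$ by $w+h(\tau)$, the submanifolds $\HH\times\{w\}$ are orthogonal to the fibres. Hence $\Gamma$ permutes them, which means that the $t_\gamma$ are constant.

We identify $\Gamma$ with a fixed group by a system of standard generators, and $E$ with $\R^2/\Z^2$ by an oriented basis of the lattice.
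The image of $\epsilon$ is a finite subgroup of $\mathrm{SL}_2(\Z)$, so for a suitable choice of the basis there are finitely many possibilities for $\epsilon$.
For fixed $\epsilon$ the cocycles $t=(t_\gamma)$ form a compact abelian Lie group $Z$, which has finitely many connected components. We choose a torsion point in each of them.

The action of $\Gamma$ is free if and only if, for every $j$, the $j$-th elliptic generator acts on $E$ as a translation of order $m_j$. This condition depends only on $\epsilon$ and on the component of $Z$ containing $t$.
That component is a complex torus, so we can deform $S$ holomorphically until $t$ is the chosen torsion point. After this we can vary the Fuchsian group in its Teichm\"uller space \cite{Ber73}.
If $\epsilon$ takes values in $\{\pm1\}$ we can also vary the complex structure of $E$, since torsion points give holomorphic sections of the universal elliptic curve. Otherwise the complex structure of $E$ is determined by $\epsilon$.
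All these parameter spaces are connected. Thus the deformation class of $S$ depends only on $\epsilon$ and on the component of $Z$.
\end{proof}

\section{Deformation classes}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{theoremmain}]
The two estimates are contained in Corollary \ref{corollarybetti}, Lemma \ref{lemmadelta} and Proposition \ref{propositionmult}.

Let $X$ satisfy \eqref{hyp}. It is obtained from a minimal K\"ahler surface $S$ by at most $b_2(X)\lesssim1$ blow-ups. By Remark \ref{remarkblowup} it is enough to show that there are finitely many
possibilities for the deformation class of $S$. The numbers $q$ and $p_g$ are bimeromorphic invariants, and they are bounded by Lemma \ref{lemmaforms}. So $\chi(\sO_S)$ is bounded too.

If $\kappa(S)=-\infty$, then $S$ is $\PP^2$ or a $\PP^1$-bundle over a curve of genus $q$, and we use Theorem \ref{theoremclassification}(1). If $\kappa(S)=0$ we use Theorem \ref{theoremclassification}(2).
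If $\kappa(S)=2$, then $1\leq K_S^2\leq9\chi(\sO_S)$ and Theorem \ref{theoremclassification}(3) applies.

If $\kappa(S)=1$, the genus of the base is at most $q$. The number of multiple fibres and their multiplicities are bounded by Lemma \ref{lemmadelta} and Proposition \ref{propositionmult}.
We conclude with Theorem \ref{theoremclassification}(4) if $\chi(\sO_S)>0$, and with Lemma \ref{lemmachizero} if $\chi(\sO_S)=0$.
\end{proof}

\begin{remark}
The exponential bound for the Betti numbers is optimal up to the value of $c$. Indeed there are hyperbolic curves of genus $g$ and diameter $(1+o(1))\log g$ \cite{BCP21}.
The product of such a curve with a small sphere satisfies \eqref{hyp} with $D=(1+o(1))\log g$, and its first Betti number is $2g$.
\end{remark}

\subsection{Surfaces of small diameter}

\begin{proof}[Proof of Theorem \ref{theoremgap}]
For $D\leq1$ the constants implicit in the symbol $\lesssim$ are absolute. So by Corollary \ref{corollarybetti} the integer $K_X^2$ is non-negative if $D$ is small enough.
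For small $D$ the inequality $\delta\lesssim D^2$ of Lemma \ref{lemmadelta} contradicts \eqref{hurwitz}, so $\kappa(X)\neq1$.

Suppose that $\kappa(X)=2$, and let $N$ be the pull-back of the canonical class of the minimal model. Then $N$ is nef and $N^2\geq1$. By the Hodge index theorem we have
$$
\sqrt{2V}\leq N\cdot\omega\leq K_X\cdot\omega\leq V/\pi.
$$
So $V\geq2\pi^2$, which contradicts \eqref{liyau} for small $D$.

If $\kappa(X)=0$, the inequality $K_X^2\geq0$ shows that $X$ is minimal. If $\kappa(X)=-\infty$ and $X$ is not rational, then $X$ is a $k$-fold blow-up of a $\PP^1$-bundle over a curve of genus $q\geq1$.
Since $K_X^2=8(1-q)-k$, we obtain $q=1$ and $k=0$. This gives the list.

By Yau's theorem \cite{Yau78b} a K\"ahler surface carries a metric of non-negative Ricci curvature as soon as its first Chern class contains a semipositive form. This applies to the minimal surfaces of Kodaira dimension zero.
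A rational surface with $K_X^2\geq0$ is deformation equivalent to $\PP^1\times\PP^1$ or to the blow-up of $\PP^2$ in at most nine points, which we are free to choose by Remark \ref{remarkblowup}.
For at most eight general points we get a del Pezzo surface. For the nine base points of a general pencil of cubics the anticanonical bundle is globally generated.
Finally an elliptic curve carries polystable bundles of rank two of either parity. Their projectivisations are flat $\mathrm{PU}(2)$-bundles, so they have K\"ahler metrics which are locally isometric to $\PP^1\times\C$.
\end{proof}

\end{document}
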